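# Sharp discrete restriction for ellipsephic sets, and decoupling for fractal subsets of the moment curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the growth exponent of the weighted Vinogradov mean value over integers with restricted digits, for every base, digit set, degree and real moment $p\ge2$. It is given by an exact formula in terms of the exponent for the linear equation. In particular, for a digit set of dimension $\alpha$, the Vinogradov system of degree $k$ has diagonal behaviour whenever $s\le 1+(k^2+k-2)/(2\alpha)$. No additive hypothesis on the digits is needed. The underlying decoupling theorem also proves a conjecture of Demeter and Fu for the parabola, and its analogue in every degree.

## 1. Introduction

Fix a base $b\ge2$ and a digit set $\mathcal D\subset\{0,\dots,b-1\}$ of size $r\ge2$. Put
$$E_n=\Big\{\sum_{i<n}d_ib^i:d_i\in\mathcal D\Big\},\qquad X=b^n,\qquad Y=r^n=X^\alpha .$$
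Let $k\ge2$, $N=k(k+1)/2$, $\gamma(t)=(t,\dots,t^k)$ and $e(t)=e^{2\pi it}$. For a finite set $E\subset\mathbb Z$ and real $p\ge2$, let $K_{k,p}(E)$ be the least constant such that
$$\int_{[0,1]^k}\Big|\sum_{u\in E}a_ue(x\cdot\gamma(u))\Big|^p dx\le K_{k,p}(E)\Big(\sum_{u\in E}|a_u|^2\Big)^{p/2}\tag{1.1}$$
for all complex weights $a_u$. Define $K_{1,p}(E)$ in the same way, with $\gamma(t)=t$. The number $I_{s,k}(X)$ of solutions in $E_n$ of
$$x_1^j+\dots+x_s^j=y_1^j+\dots+y_s^j\qquad(1\le j\le k)$$
satisfies $Y^s\le I_{s,k}(X)\le K_{k,2s}(E_n)Y^s$.

### Previous results

The theorem of Bourgain–Demeter–Guth [4] and Wooley [12] gives $K_{k,p}(E_n)\ll X^\varepsilon(1+Y^{p/2-N})$.

Biggs [2, 3] considered prime bases, with digits drawn from a set in which each integer $h$ has $O(h^\varepsilon)$ representations as a sum of $t$ elements. She obtained $K_{k,2tN}(E_n)\ll X^\varepsilon$, and the same bound for polynomial systems with non-vanishing Wronskian. Every finite set satisfies her hypothesis, so this statement must be read with $b$ large in terms of $\varepsilon$, as in [5, §1.3]. For a fixed base, the estimate underlying it is
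$$K_{k,Np}(E_n)\ll X^\varepsilon K_{1,p}(E_n)^N.\tag{1.2}$$
Chang, de Dios Pont, Greenfeld, Jamneshan, Li and Madrid [5] proved the decoupling form of (1.2) for $k=2$, all bases and all real $p\ge2$. They noted that it extends to all $k$, and left open whether it is sharp.

For $k=2$, $p>6$ and $\alpha<1$, Demeter and Fu [6] proved $K_{2,p}(E_n)\ll X^\varepsilon Y^{p/2-3-c}$ with $c=c(p,\alpha)>0$. They deduced this from a decoupling inequality for Ahlfors regular sets of dimension $\alpha$. They conjectured that such sets decouple with no power loss up to $p=2+4/\alpha$, which was known only for $\alpha=1$. Altaf and Maldague [1] proved the sharp square function estimate for such sets when $\alpha\ge1/2$; its range is $p\le2+2/\alpha\le6$.

### New results

**Theorem 1.** *For all $b$, $\mathcal D$, $k\ge2$, real $p\ge2$ and $\varepsilon>0$,*
$$1+K_{1,p}(E_n)X^{1-N}\ \ll\ K_{k,p}(E_n)\ \ll\ X^\varepsilon\big(1+K_{1,p}(E_n)X^{1-N}\big).$$
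*The upper bound also holds when $\gamma$ in (1.1) is replaced by any $\phi\in\mathbb Z[t]^k$ whose Wronskian $\det(\phi_j^{(i)})_{1\le i,j\le k}$ is not identically zero. The implied constants are independent of $n$.*

This contains (1.2), because $K_{1,Np}\le Y^{(N-1)p/2}K_{1,p}$ and $Y^{p/2}/X\ll K_{1,p}$.

**Corollary 2.** *For every digit set,*
$$K_{k,p}(E_n)\ll X^\varepsilon\qquad\text{for }\ 2\le p\le 2+\frac{k^2+k-2}{\alpha}.$$
*Thus $I_{s,k}(X)\ll X^\varepsilon Y^s$ for $s\le1+(N-1)/\alpha$. For every integer $s\ge 1$,*
$$I_{s,k}(X)\ll X^\varepsilon Y^s\big(1+r_s^nX^{1-N}\big),\qquad r_s=\max_c\#\Big\{d\in\mathcal D^s:\sum_i d_i\equiv c \bmod b\Big\}.$$
*The range of $p$ is the largest that is valid for all digit sets of dimension at most $\alpha$.*

For example, take $b=3$, $\mathcal D=\{0,1\}$ and $k=2$. Then $I_{4,2}(X)\ll X^\varepsilon Y^4$, which is sharp. Also $r_6=22$, so $I_{6,2}(X)\ll156.5^n$. The bound in [5] is $X^\varepsilon216^n$, and the standard lower bound is $\gg Y^{12}X^{-3}>151.7^n$.

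Theorem 1 is sharp for the weighted mean value. We do not claim a matching lower bound for the unweighted count outside the diagonal range. Our constants are ineffective.

### The decoupling theorem

A *level-$n$ interval* is $\theta=[c_\theta,c_\theta+b^{-n})$ with $c_\theta=ub^{-n}$ and $u\in\{0,\dots,b^n-1\}$. We identify $\theta$ with $u$. Let $A_\theta$ be the affine map with $A_\theta\gamma(t)=\gamma(c_\theta+b^{-n}t)$. Its linear part $M_\theta$ has columns $b^{-nl}\gamma^{(l)}(c_\theta)/l!$ for $1\le l\le k$, and determinant $b^{-nN}$. Put
$$R=\prod_{l=1}^k[-2^l,2^l],\qquad R_\theta=A_\theta R.$$
These are the usual decoupling boxes, and $\gamma(\theta)$ lies in the interior of $R_\theta$. The binomial theorem gives $A_\theta R\subset R$. Hence $R_{\theta'}\subset R_\theta$ whenever $\theta'\subset\theta$.

For each $n\ge 0$, let $\mathcal E_n$ be a non-empty collection of non-empty subsets of $\{0,\dots,b^n-1\}$. Call $(\mathcal E_n)$ *hereditary* if, for every $E\in\mathcal E_{n+m}$:

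- the set $\{\lfloor u/b^m\rfloor:u\in E\}$ lies in $\mathcal E_n$;
- each non-empty fibre $\{0\le v<b^m:ub^m+v\in E\}$ lies in $\mathcal E_m$.

The family $\mathcal E_n=\{E_n\}$ is an example. Let $D(n)$ be the least constant such that
$$\Big\|\sum_{\theta\in E}f_\theta\Big\|_p^p\le D(n)\Big(\sum_{\theta\in E}\|f_\theta\|_p^2\Big)^{p/2}\tag{1.3}$$
for all $E\in\mathcal E_n$ and all Schwartz functions $f_\theta$ on $\mathbb R^k$ with $\operatorname{supp}\widehat{f_\theta}\subset R_\theta$. **All logarithms are to base $b$.** Put
$$K(n)=\max_{E\in\mathcal E_n}K_{1,p}(E),\qquad\kappa=\liminf_{n\to\infty}\frac{\log K(n)}n .$$

**Theorem 3.** *For every hereditary family, every $k\ge2$ and every real $p\ge2$,*
$$\lim_{n\to\infty}\frac{\log D(n)}n=\max\{0,\ \kappa-(N-1)\}.$$

**Corollary 4.** *Let $0<\alpha\le1$ and $C\ge1$. Let $E$ be a set of level-$n$ intervals. Suppose that, for $0\le j\le j'\le n$, each level-$j$ interval contains at most $Cb^{\alpha(j'-j)}$ level-$j'$ intervals meeting $E$. Then for $2\le p\le2+(k^2+k-2)/\alpha$, inequality (1.3) holds for $E$ with constant $O(b^{\varepsilon n})$. The implied constant depends only on $b,k,p,\alpha,C,\varepsilon$.*

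For $k=2$ this proves the conjecture of Demeter and Fu, after the usual splitting of each of their caps into $O(1)$ pieces.

### Method

We study the entropy, scale by scale, of a random point with density proportional to $|f|^p$, where $f$ nearly extremises (1.3). The key is a dichotomy for a typical direction $\xi$. Roughly, at most scales either the projection of the point onto $\gamma'(\xi)$ is uniformly distributed, or that projection determines the point. In the first case $L^2$ orthogonality shows that nothing is lost. In the second case we lose $\kappa$ but gain $2+\dots+k=N-1$.

The use of local entropy averages comes from Hochman and Shmerkin [9]. Proposition 7 is modelled on M. Wu's planar projection theorem with countably many exceptions [13]; see also Orponen [10]. From Wu we take the idea that perturbing a bad direction increases dimension. He uses Hochman's inverse theorem [8], whereas we use the classification of closed subgroups of $\mathbb R$. We use no earlier decoupling or projection theorem.

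## 2. Reductions

Given $(f_\theta)$ at level $n$, and an interval $\theta$ of lower level, write $f_\theta$ for the sum of the $f_{\theta'}$ with $\theta'\subset\theta$. It has Fourier support in $R_\theta$. Rescaling by $A_\theta$ and using heredity gives
$$\|f_\theta\|_p^p\le D(n-j)\Big(\sum_{\theta'\subset\theta,\ \text{level }n}\|f_{\theta'}\|_p^2\Big)^{p/2}\qquad(\theta\text{ of level }j).\tag{2.1}$$
So $D(n+m)\le D(n)D(m)$, and $\eta_0=\lim n^{-1}\log D(n)\ge0$ exists.

Inequality (1.3) also holds for trigonometric polynomials $f_\theta$ with frequencies in the interior of $R_\theta$, with mean values over $\mathbb R^k$ in place of integrals. To see this, multiply by $\chi(\lambda x)$, where $\widehat\chi\in C_c^\infty$, and let $\lambda\to0$. Mean values are invariant under invertible affine changes of the frequencies. Hence
$$K_{k,p}(E)\le D(n)\qquad(E\in\mathcal E_n).\tag{2.2}$$

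**Lower bounds.** Let $F$ be the sum in (1.1), with $E\subset[0,X)$. Nikolskii's inequality in the variables $x'=(x_2,\dots,x_k)$ gives
$$|F(x_1,0)|^p\ll X^{N-1}\int_{[0,1]^{k-1}}|F(x_1,x')|^pdx'.$$
Integrating over $x_1$ gives $K_{k,p}(E)\gg K_{1,p}(E)X^{1-N}$. Since also $K_{k,p}(E)\ge1$, the lower bounds in Theorems 1 and 3 follow.

For the rest of this section, assume Theorem 3.

**Proof of Theorem 1.** By the definition of $\kappa$ we have $b^{\kappa n}\ll X^\varepsilon K(n)$. So (2.2) gives the upper bound for $\gamma$.

For general $\phi$ we use the iteration of Pramanik and Seeger [11]. After taking linear combinations, we may assume that the degrees satisfy $1\le e_1<\dots<e_k$. At a cost of $n^{O(1)}$, restrict to $u\in E_n\cap[b^{m-1},b^m)\subset E_m$, where we may take $m$ large. The curves $\Gamma(t)=(b^{-me_i}\phi_i(b^mt))_i$ converge as $m\to\infty$ to a monomial curve. They therefore have uniformly bounded derivatives on $[1/b,1]$, and $|\det(\Gamma',\dots,\Gamma^{(k)})|\gg1$ there.

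Fix $L$ with $D(L)\le b^{(\eta_0+\varepsilon)L}$. By Taylor's theorem, the arc of $\Gamma$ over a level-$j$ interval is an affine image of a curve $\gamma(t)+O(b^{-j})$, $0\le t\le1$. For $j\ge j_0(L)$, the part of this curve over each level-$L$ interval $\vartheta$ lies in the interior of $R_\vartheta$. So we may decouple from level $j$ to level $j+L$ at cost $D(L)$. Use the triangle inequality to reach the first level $j\ge j_0$ with $j\equiv m\bmod L$, and then iterate up to level $m$. The total cost is $O(b^{(\eta_0+\varepsilon)m})$, as required. ∎

**Proof of Corollaries 2 and 4.** Parseval's identity and the trivial bound give $K_{1,p}(E)\le|E|^{p/2-1}$. This proves the first assertion of Corollary 2. The sets in Corollary 4 form a hereditary family with $\kappa\le\alpha(p/2-1)$, so that corollary follows too.

By Cauchy–Schwarz, $K_{1,2s}(E_n)\le\max_h\#\{u\in E_n^s:\sum u_i=h\}$. Choosing the digits from the lowest upwards shows that this is at most $r_s^n$.

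Optimality for $\alpha=1$ follows from the full digit set. For $\alpha<1$, take $\mathcal D=\{0,\dots,r-1\}$ and $b=\lceil r^{1/\alpha}\rceil\ge4r$, as in [6, §2]. The $x\in[0,1)$ whose first $n$ digits are less than $\lfloor b/4r\rfloor$ form a set of measure at least $(8r)^{-n}$. On this set $|\sum_{u\in E_n}e(ux)|\ge(r/2)^n$. So $K_{1,p}(E_n)\ge(2^{-p-3}r^{p/2-1})^n$. If $p/2-1>(N-1)/\alpha$ and $r$ is large, the lower bound in Theorem 1 is then a positive power of $X$. ∎

It remains to prove that $\eta_0\le\max\{0,\kappa-N+1\}$.

## 3. A projection theorem

### 3.1 Entropy

We write $H$, $h$ and $I$ for Shannon entropy, differential entropy and mutual information; see [7]. The letters $g,g',g_j,\dots$ denote standard Gaussian variables or vectors, independent of everything introduced before them.

Let $Z$ be a random vector in $\mathbb R^k$ with finite second moment. An *observation* of $Z$ is a vector $O=MZ+g$, where $M$ is a fixed matrix. Its *precision* is $P=M^TM$. The information $\mathcal I_Z(P)=I(Z;O)$ depends only on $P$, and precisions add when observations with independent noises are combined. For positive definite $P$,
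$$\mathcal I_Z(P)=h(Z+P^{-1/2}g)+\tfrac12\log\det P-h(g).$$
Adding independent noise increases entropy, so
$$0\le\mathcal I_Z(P')-\mathcal I_Z(P)\le\tfrac12\log\frac{\det P'}{\det P}\qquad(0<P\le P').\tag{3.1}$$

We use three further standard facts. In the first two, the noise in $O$ is independent of $(Z,\mathcal A,\mathcal A')$.

- **(I1)** $I(Z;O\mid\mathcal A,\mathcal A')\le I(Z;O\mid\mathcal A)$.
- **(I2)** If $M$ has at most $k$ rows and $\mathbb E|MZ-\varphi(\mathcal A)|^2\le C$ for some function $\varphi$, then $I(Z;O\mid\mathcal A)\le\frac k2\log(1+C)$.
- **(I3)** (Gibbs' inequality.) For $G\ge0$ we have $\mathbb E\log G(Z)+h(Z)\le\log\int G$. The same holds for discrete variables, with $H$ and a sum.

### 3.2 Averaging over scales

Put $T=\lfloor\sqrt n\rfloor$ and
$$\operatorname{Av}_j\varphi(j)=\sum_{T\le j\le T^2}\frac{\varphi(j)}j\Big/\sum_{T\le j\le T^2}\frac1j .$$

**Lemma 5.** *Let $\varphi=\varphi_n$ be uniformly bounded, and fix integers $l,m\ge1$. As $n\to\infty$, we have $\operatorname{Av}_j\varphi(j+m)=\operatorname{Av}_j\varphi(j)+o(1)$ and*
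$$\operatorname{Av}_a\ \frac1a\sum_{\substack{0\le j<la\\ j\equiv a\bmod m}}\varphi(j)=\frac lm\operatorname{Av}_j\varphi(j)+o(1).$$

*Proof.* The first claim is clear. In the second, the coefficient of $\varphi(j)$ before normalisation is $\sum a^{-2}$, summed over $T\le a\le T^2$ with $a>j/l$ and $a\equiv j\bmod m$. It equals $l/(mj)+O(j^{-2})$ for $lT\le j\le T^2$. It is $O(T^{-1})$ for $j<lT$, and $O(T^{-2})$ for $T^2<j<lT^2$. The total error is $O(1)$, while the normalising sum tends to infinity. ∎

Let $(Z_n)$ be any sequence of random vectors in $\mathbb R^k$ with finite second moments, indexed by infinitely many $n$. By (3.1) and Arzelà–Ascoli, we may pass to a subsequence along which
$$\Phi(P)=\lim_n\operatorname{Av}_j\big[\mathcal I_{Z_n}(b^{-2j}P)-\mathcal I_{Z_n}(b^{-2j}\mathrm{Id})\big]$$
exists for every $P>0$. By (3.1), (I1) and Lemma 5 respectively:

- **(F1)** $0\le\Phi(P')-\Phi(P)\le\frac12\log(\det P'/\det P)$ for $P\le P'$.
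- **(F2)** For fixed $Q\ge0$, the difference $\Phi(P+Q)-\Phi(P)$ is non-increasing in $P$.
- **(F3)** $\Phi(b^2P)=\Phi(P)+\Delta$, where $\Delta=\Phi(b^2\mathrm{Id})$.

Let $Q,Q'\ge0$ have complementary ranges $V,V'$, and consider the increments
$$\Phi(b^{2L+2}Q+Q')-\Phi(b^{2L}Q+Q'),\qquad L\in\mathbb Z.$$
By (F3), replacing $L$ by $L+1$ has the same effect as replacing $Q'$ by $b^{-2}Q'$. So by (F2) the increments are non-decreasing in $L$. They are bounded by (F1). Their limit is
$$d(V)=\lim_{L\to\infty}L^{-1}\Phi(\mathrm{Id}+b^{2L}Q),$$
which depends only on $V$ by (F1). In particular,
$$\Phi(b^2Q+Q')-\Phi(Q+Q')\le d(V).\tag{3.2}$$

For $\xi\in\mathbb R$ put
$$d_l(\xi)=d\big(\operatorname{span}(\gamma'(\xi),\dots,\gamma^{(l)}(\xi))\big),\qquad\delta_l=d_l(\xi)-d_{l-1}(\xi).$$
Thus $d_0=0$ and $d_k=\Delta$. Also put $q_l=\gamma^{(l)}(\xi)\gamma^{(l)}(\xi)^T$ and $\Psi(c)=\Phi(\sum_lb^{2c_l}q_l)$ for $c\in\mathbb R^k$.

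**Lemma 6.** *For fixed $y\in\mathbb Z^k$, we have $\Psi(c+y)-\Psi(c)\to\sum_ly_l\delta_l$ as $\min_l(c_l-c_{l+1})\to\infty$. In particular $0\le\delta_l\le1$.*

*Proof.* It suffices to treat $y=\mathbf 1_l=(1,\dots,1,0,\dots,0)$, with $l$ ones, since these vectors generate $\mathbb Z^k$. The case $l=k$ is (F3).

For $l<k$, let $u(c)=\Psi(c+\mathbf 1_l)-\Psi(c)$. Then $u(c)\le d_l$ by (3.2). By (F2), $u$ is non-increasing in $c_i$ for $i>l$. Since
$$u(c)=\Delta-[\Psi(c+\mathbf 1_k)-\Psi(c+\mathbf 1_l)],$$
it is non-decreasing in $c_i$ for $i\le l$. Finally $u(c+\mathbf 1_k)=u(c)$. Hence $u(c)\ge u(L\mathbf 1_l)$ once all gaps are at least $L+1$, and $u(L\mathbf 1_l)\to d_l$ as $L\to\infty$. The last assertion follows from (F1). ∎

### 3.3 The dichotomy

For $\tau\ne0$ put $v_l=\tau^{l-1}\gamma^{(l)}(\xi)/(l-1)!$, so that $v:=v_1+\dots+v_k=\gamma'(\xi+\tau)$. Define
$$W^j=b^{-j}(v_1\cdot Z_n,\dots,v_k\cdot Z_n),\qquad B^j=W^j+g.$$
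For a probability measure $\rho$ on $\mathbb R$, let $\mathcal H_L(\rho)$ be the differential entropy of $\rho*\mathcal N(0,b^{-2L})$. Given $m\ge1$, put
$$\mathsf H^j=\mathcal H_m\big(\operatorname{law}(W_1^j\mid B^j)\big).$$
This is a function of $B^j$. It is positive when the conditional law is close to a Gaussian of variance one.

**Proposition 7.** *For all but countably many $\xi$, the following holds with $\beta=1-\max_{2\le l\le k}\delta_l$. For every $m\ge1$ there is $\tau\neq0$ such that*
$$\liminf_n\operatorname{Av}_j\mathbb E\,\mathsf H^j\ge m(\delta_1-1),\qquad\limsup_n\operatorname{Av}_j\mathbb P(\mathsf H^j\le0)\le\beta+\frac1m .$$

*Proof.* Discard those $\xi$ with $\liminf_{\tau\to0}d_1(\xi+\tau)>d_1(\xi)$. Each of them is the only point of some rational interval at which $d_1$ is below some rational number, so there are only countably many. For any other $\xi$, choose non-zero $\tau_i\to0$ with
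$$\limsup_i d_1(\xi+\tau_i)\le\delta_1.\tag{3.3}$$

The matrix $\sum_lv_lv_l^T$ has the form $\sum_lb^{2c_l}q_l$, with gaps tending to infinity as $\tau\to0$. So Lemma 6 applies to it. With $c_0=\frac12\log(2\pi e)>0$ we have
$$\mathbb E\,\mathcal H_L\big(\operatorname{law}(W_l^j\mid B^j)\big)=I(Z_n;b^LW_l^j+g'\mid B^j)-L+c_0.$$
Therefore, for each integer $L\ge1$,
$$\liminf_{\tau\to0}\ \lim_n\operatorname{Av}_j\mathbb E\,\mathcal H_L\big(\operatorname{law}(W_l^j\mid B^j)\big)\ge L(\delta_l-1)+c_0.\tag{3.4}$$
This gives the first inequality for all small $\tau$.

Suppose that the second inequality fails for infinitely many $\tau_i$, and keep only these. Choose $n=n_i$ such that $\operatorname{Av}_j\mathbb P(\mathsf H^j\le0)>\beta+1/m$. We may take $n_i$ so large that the averages in (3.4) for $L\le i$, and the averaged informations in Step 1, are within $1/i$ of their limits in $n$. Draw $j$ at random with the weights of $\operatorname{Av}$, independently of $Z_n$. Condition all informations and laws on $j$, and write $W,B$ for $W^j,B^j$.

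**Step 1: independence in two coordinate systems.** Let $O_l=\sqrt{b^2-1}\,W_l+g_l'$. By Lemma 6, as $i\to\infty$,
$$\sum_lI(W;O_l\mid B)-I(W;O_1,\dots,O_k\mid B)\to0.\tag{3.5}$$
The left side is the expected relative entropy of $\operatorname{law}(O_1,\dots,O_k\mid B)$ with respect to the product of its marginals.

Now let $\Lambda w=(w_1+\dots+w_k,w_2,\dots,w_k)$. Put $B'=\Lambda W+g$, with the same $g$ as in $B$, and $O_l'=\sqrt{b^2-1}\,(\Lambda W)_l+g_l'$. We claim that
$$I(O_1';O_2',\dots,O_k'\mid B')\to0.\tag{3.6}$$
Put $Q'=\sum_{l\ge2}v_lv_l^T$ and
$$u(L)=\Phi(b^2vv^T+b^{2L}Q')-\Phi(vv^T+b^{2L}Q').$$
The left side of (3.6) is $u(0)-u(1)+o(1)$. By (F2), $u$ is non-increasing. By (3.2), $u(0)\le d_1(\xi+\tau_i)$.

Replacing $v$ by $v_1$ changes both quadratic forms in $u(L)$ by a factor $1+O(b^{-L})$, uniformly in $\tau$. So (F1) and Lemma 6 give $\liminf_iu(L)\ge\delta_1-O(b^{-L})$. With (3.3), this gives $\limsup_i(u(0)-u(1))\le O(b^{-L})$ for every $L\ge1$. The claim follows.

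**Step 2: a limit.** Let $\rho$ and $\rho'$ be the conditional laws of $W$ given $B$ and given $B'$, each translated by $-W$. They are random probability measures on $\mathbb R^k$. By Bayes' formula they are obtained from one common measure by applying the weights $e^{-|w-g|^2/2}$ and $e^{-|\Lambda w-g|^2/2}$. Thus
$$e^{-|\Lambda w-g|^2/2}\rho(dw)\ \propto\ e^{-|w-g|^2/2}\rho'(dw).\tag{3.7}$$

Put $\sigma=\int|w|^2d\rho$. A sample from the conditional law of $W$ given $B$ differs from $B$ by a standard Gaussian, so $\mathbb E\sigma\le4k$. Likewise $\mathbb E\int|\Lambda w|^2d\rho'\le4k$. Hence the quadruples $(g,\rho,\rho',\sigma)$ are tight. By Skorokhod's theorem we may assume that they converge almost surely along a subsequence, the measures converging weakly.

On sets of measures with bounded second moment, $\mathcal H_L$ is weakly continuous. Indeed, the smoothed densities $q$ are uniformly bounded and converge pointwise, and the bound $|q\log q|\ll q(1+|y|)+e^{-|y|/2}$ controls the tails. For the marginals $\rho_l$ of $\rho$ we also have
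$$c_0-L\le\mathcal H_L(\rho_l)\le c_0+\tfrac12\log(1+\sigma).\tag{3.8}$$
So $\mathcal H_L(\rho_l)$ converges almost surely and in mean.

From now on $g,\rho,\rho',\sigma$ denote the limits. They satisfy (3.7) and (3.8), and
$$\mathbb E\,\mathcal H_L(\rho_l)\ge L(\delta_l-1),\qquad\mathbb P(\mathcal H_m(\rho_1)\le0)\ge\beta+1/m.\tag{3.9}$$
Relative entropy is weakly lower semicontinuous, and Gaussian smoothing can be undone using characteristic functions. So (3.5), (3.6) and Fatou's lemma show that, almost surely:

- $\rho=\rho_1\otimes\dots\otimes\rho_k$;
- under $\Lambda_*\rho'$, the first coordinate is independent of the others.

**Step 3: rigidity.** Fix such an outcome. Write $w=(y,z)$ with $z\in\mathbb R^{k-1}$, and let $s(z)$ be the sum of the coordinates of $z$. Let $\rho_1'$ be the first marginal of $\Lambda_*\rho'$. Define non-zero Radon measures
$$\nu(dy)=e^{(y-g_1)^2/2}\rho_1(dy),\qquad\nu'(dy)=e^{(y-g_1)^2/2}\rho_1'(dy).$$
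By (3.7), the image of $\nu\otimes\rho_2\otimes\dots\otimes\rho_k$ under $\Lambda$ is the product of $\nu'$ with a measure in $z$. Hence the translate of $\nu$ by $s(z)$ is a multiple of $\nu'$ for almost every $z$. By continuity this holds for all $z\in\prod_{l\ge2}\operatorname{supp}\rho_l$.

Let $\Gamma$ be the set of $t\in\mathbb R$ for which the translate of $\nu$ by $t$ is a multiple of $\nu$. It is a closed subgroup of $\mathbb R$, and it contains $\operatorname{supp}\rho_l-\operatorname{supp}\rho_l$ for each $l\ge2$. There are two cases.

*If $\Gamma=\mathbb R$*, the multiplier is a continuous homomorphism into the positive reals, so $\nu=Ce^{cy}dy$. Then $\rho_1$ is a Gaussian of variance one, and $\mathcal H_m(\rho_1)>0$.

*If $\Gamma$ is discrete*, each $\rho_l$ with $l\ge2$ is supported on an arithmetic progression. It has finite variance, and hence finite Shannon entropy. Therefore $\mathcal H_L(\rho_l)\le H(\rho_l)+c_0-L$.

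It follows that $\mathcal H_L(\rho_l)/L\to-1$ as $L\to\infty$, for every $l\ge2$, on the event $\{\mathcal H_m(\rho_1)\le0\}$. By (3.8), (3.9) and the reverse Fatou lemma,
$$\delta_l-1\le-\mathbb P(\mathcal H_m(\rho_1)\le0)\le-\beta-1/m\qquad(2\le l\le k).$$
This contradicts the definition of $\beta$. ∎

## 4. A local estimate

From here on, constants in $O(\cdot)$ and $\ll$ depend only on $b,k,p$. Let $E\in\mathcal E_n$ and let $(f_\theta)$ be as in (1.3). Put $\omega(z)=\exp(-|z|^{1/2})$, and for an interval $\theta$ of any level up to $n$ define
$$F_\theta(x)=\int_{\mathbb R^k}|f_\theta(x+M_\theta^{-T}z)|\,\omega(z)\,dz.$$
This is everywhere positive unless $f_\theta\equiv0$. By Minkowski's inequality and the subadditivity of $|z|^{1/2}$,
$$\|F_\theta\|_p\ll\|f_\theta\|_p,\qquad F_\theta(x+y)\le F_\theta(x)\exp\big(|M_\theta^Ty|^{1/2}\big).\tag{4.1}$$

The function $G_{\theta,x}(z)=e(-\gamma(c_\theta)\cdot M_\theta^{-T}z)f_\theta(x+M_\theta^{-T}z)$ has Fourier support in $R$. Choose $\psi$ such that $\widehat\psi$ is a cut-off of Gevrey class $3/2$ equal to $1$ on $R$. Then $|\psi|+|\nabla\psi|\ll\omega$ and $G_{\theta,x}=G_{\theta,x}*\psi$. Hence
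$$|G_{\theta,x}(z)|+|\nabla G_{\theta,x}(z)|\ll F_\theta(x)\qquad(|z|\le1).\tag{4.2}$$
In particular $|f_\theta|\ll F_\theta$.

Fix an interval $\theta_0$ of level $a_0$ with $f_{\theta_0}\not\equiv0$, and a point $\xi$ in its closure. For $a_0\le j\le n$ put
$$S_j=\Big(\sum_{\theta\subset\theta_0,\ \text{level }j}F_\theta^2\Big)^{1/2}.$$
For the intervals in this sum, $|M_\theta^Ty|\ll b^{-j}|\gamma'(c_\theta)\cdot y|+b^{-2j}|y|$. So (4.1) gives
$$|\log S_j(x+y)-\log S_j(x)|\ll\big(b^{-j}|\gamma'(\xi)\cdot y|+b^{-j-a_0}|y|\big)^{1/2}.\tag{4.3}$$

Let $\mathbf e=(1,0,\dots,0)$. Write $K_p(m)=K(m)$ and $K_2(m)=1$.

**Lemma 8.** *There is $m_0=m_0(b,k)$ such that for $m\ge m_0$, $a_0\le j\le n-m$, $q\in\{2,p\}$ and $x\in\mathbb R^k$,*
$$\int_{\mathbb R}S_j(x+tb^{j+m}\mathbf e)^qe^{-t^2}dt\ll K_q(m)\,S_{j+m}(x)^q.$$

*Proof.* Let $\theta$ have level $j$. Its relevant subintervals $\theta'$ of level $j+m$ have $c_{\theta'}=c_\theta+ub^{-j-m}$, where $u$ runs over a set in $\mathcal E_m$. Since $M_{\theta'}^T(b^{j+m}\mathbf e)=\mathbf e$, we have
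$$|f_\theta(x+tb^{j+m}\mathbf e)|=\Big|\sum_{\theta'}e(ut)\,G_{\theta',x}(t\mathbf e)\Big|.$$
Write $G_{\theta',x}(t\mathbf e)$ as its value at $0$ plus the integral of its derivative. Minkowski's inequality, the definition of $K_q(m)$ and (4.2) then give
$$\|f_\theta(x+tb^{j+m}\mathbf e)\|_{L^q_t[0,1]}\ll K_q(m)^{1/q}\Big(\sum_{\theta'}F_{\theta'}(x)^2\Big)^{1/2}.\tag{4.4}$$

The matrix $M_\theta^{-1}M_{\theta'}$ equals $M_\vartheta$ for a level-$m$ interval $\vartheta$. Its norm is $O(b^{-m})$, which is at most $1/4$ for $m\ge m_0$. Thus $F_{\theta'}(x+M_\theta^{-T}z)\le F_{\theta'}(x)\omega(z)^{-1/2}$ by (4.1). Apply (4.4) at the point $x+M_\theta^{-T}z$ and integrate against $\omega(z)$. This shows that (4.4) also holds with $F_\theta$ in place of $f_\theta$.

Summing the squares over $\theta$ and using Minkowski's inequality, we get
$$\int_0^1S_j(x+tb^{j+m}\mathbf e)^qdt\ll K_q(m)S_{j+m}(x)^q.$$
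Apply this at the points $x+ib^{j+m}\mathbf e$, $i\in\mathbb Z$. By (4.1), $S_{j+m}$ is at most $\exp(|i|^{1/2})S_{j+m}(x)$ there. Summing over $i$ proves the lemma. ∎

## 5. Proof of Theorem 3

Suppose for a contradiction that $\eta_0>\eta>\max\{0,\kappa-N+1\}$.

### Step 1: functions that are extremal at all scales

Since $D(n)b^{-\eta n}\to\infty$, there are infinitely many $n$ with $D(n-a)\le b^{-\eta a}D(n)$ for all $0\le a\le n$. For each such $n$, choose $f=\sum f_\theta\neq0$ attaining (1.3) within a factor $2$. By (2.1),
$$\Big(\sum_{\theta\text{ of level }a}\|f_\theta\|_p^2\Big)^{p/2}\le2b^{-\eta a}\|f\|_p^p\qquad(0\le a\le n).\tag{5.1}$$

### Step 2: uncountably many directions

Write $a(\theta)$ for the level of $\theta$. Put $f_\theta=0$ if $a(\theta)>n$ or if $\theta$ does not meet $E$. Let $\mu_n$ be the probability measure with density proportional to $|f|^p$.

By (5.1), $\sum_\theta b^{\eta a(\theta)/2}\|f_\theta\|_p^p\le C_\eta\|f\|_p^p$. Hence there is $C$, independent of $n$, such that with $\mu_n$-probability at least $1/2$ the family $\zeta_x=(f_\theta(x)/f(x))_\theta$ lies in the compact metrisable space
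$$\mathcal Z=\prod_\theta\big\{\zeta\in\mathbb C:|\zeta|\le Cb^{-\eta a(\theta)/(2p)}\big\}.$$
Pass to a subsequence along which the laws of $\zeta_x$, restricted to $\mathcal Z$, converge weakly. Take $\zeta$ in the support of the limit. Every neighbourhood of $\zeta$ has probability bounded below for large $n$. We can therefore choose sets $U_n\subset\mathbb R^k$ with
$$\mu_n(U_n)\ge1/n,\qquad\zeta_x\to\zeta\ \text{ uniformly for }x\in U_n.$$

In the limit, $\zeta([0,1))=1$, and $\zeta(\theta)$ is the sum of $\zeta$ over the children of $\theta$. Consider the infinite nested chains of intervals, one of each level, on which $\zeta$ never vanishes. They form a non-empty compact set. No chain is isolated: along an isolated chain $\zeta$ would eventually be constant and non-zero, contrary to the decay imposed by $\mathcal Z$. So there are uncountably many chains, and their limit points form an uncountable subset of $[0,1]$.

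Let $Z=Z_n$ have the law $\mu_n$ conditioned on $U_n$. Pass to a further subsequence as in §3.2. Fix a chain whose limit point $\xi$ satisfies Proposition 7. We now choose the remaining parameters, in this order:

1. an integer $m\ge m_0$;
2. a number $\tau$ as in Proposition 7;
3. the interval $\theta_0$ of level $a_0$ in the chain, with $a_0$ large in terms of $m$ and $\tau$.

Constants in $O_*(\cdot)$ and $\ll_*$ may depend on these choices, but not on $n$ or on the scales $a,j$ below. Since $\zeta(\theta_0)\ne0$, for large $n$ we have
$$|f|\ll_*|f_{\theta_0}|\quad\text{on }U_n.\tag{5.2}$$

### Step 3: an entropy inequality

Fix $a$ with $T\le a\le T^2$. The form of the density of $Z$ gives
$$\log\|f\|_p^p\le p\,\mathbb E\log|f(Z)|+h(Z)+\log n.\tag{5.3}$$
Given $Z$, choose a random level-$a$ interval $\theta\subset\theta_0$ with probability $F_\theta(Z)^2/S_a(Z)^2$. Put $\widetilde Z=Z+M_\theta^{-T}g$. Applying (I3) twice, first to $\theta$ and then to $\widetilde Z$ given $\theta$, we obtain
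$$\frac p2\log\sum_{\vartheta\subset\theta_0,\ \text{level }a}\|F_\vartheta\|_p^2\ \ge\ \frac p2H(\theta)+p\,\mathbb E\log F_\theta(\widetilde Z)+h(\widetilde Z\mid\theta).\tag{5.4}$$
By (4.1), the choice of $\theta$, and $\det M_\theta=b^{-aN}$ respectively,
$$\begin{aligned}\mathbb E\log F_\theta(\widetilde Z)&\ge\mathbb E\log F_\theta(Z)-O(1),\\ \mathbb E\log F_\theta(Z)&=\mathbb E\log S_a(Z)-\tfrac12H(\theta\mid Z),\\ h(\widetilde Z\mid\theta)&=I(Z;\widetilde Z\mid\theta)+Na+O(1).\end{aligned}$$
Since $p\ge2$, the right side of (5.4) is therefore at least
$$p\,\mathbb E\log S_a(Z)+I(Z;\theta,\widetilde Z)+Na-O(1).$$
By (4.1) and (5.1), the left side is at most $\log\|f\|_p^p-\eta a+O(1)$.

Let $O_j=b^{-j}Z+g_j$, and let $j_0\in[0,m)$ be congruent to $a$ modulo $m$. Then
$$h(Z)\le I(Z;O_{j_0})+O_*(1)\le I(Z;\theta,\widetilde Z)+I(Z;O_{j_0}\mid\theta,\widetilde Z)+O_*(1).$$
Combining these estimates with (5.3) gives
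$$(\eta+N)a\le\underbrace{p\,\mathbb E\log\frac{|f(Z)|}{S_a(Z)}}_{\Sigma_1(a)}+\underbrace{I(Z;O_{j_0}\mid\theta,\widetilde Z)}_{\Sigma_2(a)}+O_*(\log n).\tag{5.5}$$

### Step 4: the term $\Sigma_1$

Let $a_0\le j\le n-m$. Write $W=W^{j+m}$, $B=B^{j+m}=W+g$ and $\mathsf H=\mathsf H^{j+m}$, in the notation of §3.3. Define the point $x_B$ by $b^{-j-m}v_l\cdot x_B=B_l$ for all $l$. Put
$$t=W_1+b^{-m}g'-B_1,\qquad x'=x_B+tb^{j+m}\mathbf e.$$
Then $\mathbb Et^2\le2$, and the conditional law of $t$ given $B$ has entropy $\mathsf H$.

Since $v_1=\gamma'(\xi)$ and $v_1\cdot\mathbf e=1$, we have
$$\gamma'(\xi)\cdot(x_B-Z)=b^{j+m}g_1,\qquad\gamma'(\xi)\cdot(x'-Z)=b^jg'.$$
Also $|x_B-Z|$ and $|x'-Z|$ are at most $C_\tau b^{j+m}(|g|+|g'|)$. We take $a_0\ge m$ so large that $b^{a_0}\ge C_\tau b^m$. Then (4.3) gives
$$\mathbb E\log\frac{S_j(Z)}{S_{j+m}(Z)}=\mathbb E\lambda+O(1),\qquad\text{where }\ \lambda=\mathbb E\Big[\log\frac{S_j(x')}{S_{j+m}(x_B)}\ \Big|\ B\Big].$$

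Apply (I3) to $t$, conditionally on $B$, together with Lemma 8. This gives
$$q\lambda+\mathsf H\le\log K_q(m)+O\big(1+\mathbb E[t^2\mid B]\big)\qquad(q=2,p).$$
Where $\mathsf H\le0$, use $q=p$. Where $\mathsf H>0$, use $q=2$ and the inequality $p\lambda+\mathsf H\le\frac p2(2\lambda+\mathsf H)$. We obtain
$$p\,\mathbb E\log\frac{S_j(Z)}{S_{j+m}(Z)}\le\mathbb P(\mathsf H^{j+m}\le0)\log K(m)-\mathbb E\,\mathsf H^{j+m}+O(1).\tag{5.6}$$
The right side is $O(m)$, uniformly in $j$ and $n$.

Let $j_1$ be the least $j\ge a_0$ with $j\equiv a\bmod m$. By (5.2) and (4.2), $|f(Z)|\ll_*S_{j_1}(Z)$. Sum (5.6) over $j=j_1,j_1+m,\dots,a-m$. Then Lemma 5 and Proposition 7 give
$$\limsup_n\operatorname{Av}_a\frac{\Sigma_1(a)}a\le\beta\,\frac{\log K(m)}m+1-\delta_1+O(1/m).\tag{5.7}$$

### Step 5: the term $\Sigma_2$

Let $j_2$ be the least $j\ge ka$ with $j\equiv a\bmod m$. Since $|\widetilde Z-Z|\ll b^{ka}|g|$, fact (I2) gives $I(Z;O_{j_2}\mid\theta,\widetilde Z)=O(1)$. So the chain rule and (I1) give
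$$\Sigma_2(a)\le O(1)+\sum_{\substack{0\le j<ka\\ j\equiv a\bmod m}}I(Z;O_j\mid O_{j+m},\theta,\widetilde Z).\tag{5.8}$$

For $0\le l<k$, let $O_j^l$ be the observation of $(b^{-j}\gamma^{(i)}(\xi)\cdot Z)_{1\le i\le l}$ with fresh noise. It is empty when $l=0$. Put
$$\varphi_l(j)=I(Z;O_j\mid O_{j+m},O_j^l).$$
Then $0\le\varphi_l(j)\le O(m)$ by (I2).

Suppose that $la\le j<(l+1)a$ and $1\le i\le l$. The quantity
$$\gamma^{(i)}(c_\theta)\cdot\widetilde Z+\big(\gamma^{(i)}(\xi)-\gamma^{(i)}(c_\theta)\big)\cdot b^{j+m}O_{j+m}$$
is a function of $(O_{j+m},\theta,\widetilde Z)$. It approximates $\gamma^{(i)}(\xi)\cdot Z$ with $L^2$ error $O(b^{ia}+b^{j+m-a_0})=O(b^j)$. So the chain rule, (I1) and (I2) give
$$I(Z;O_j\mid O_{j+m},\theta,\widetilde Z)\le I(Z;O_j^l\mid O_{j+m},\theta,\widetilde Z)+\varphi_l(j)\le\varphi_l(j)+O(1).$$

Put $Q_l=q_1+\dots+q_l$. By (F1), (F3) and the definition of $d_l$, as $m\to\infty$,
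$$\begin{aligned}\lim_n\operatorname{Av}_j\varphi_l(j)&=\Phi\big((1+b^{-2m})\mathrm{Id}+Q_l\big)-\Phi\big(b^{-2m}\mathrm{Id}+Q_l\big)\\&=m\Delta-\Phi(\mathrm{Id}+b^{2m}Q_l)+O(1)\\&=m(\Delta-d_l)+o(m).\end{aligned}$$
Apply Lemma 5 to each range $la\le j<(l+1)a$ in (5.8). We get
$$\limsup_n\operatorname{Av}_a\frac{\Sigma_2(a)}a\le\sum_{l=0}^{k-1}(\Delta-d_l)+o(1)=\sum_{l=1}^kl\delta_l+o(1).\tag{5.9}$$
Here $o(1)$ tends to zero as $m\to\infty$, and does not depend on $\tau$ or $a_0$.

### Step 6: conclusion

Divide (5.5) by $a$, apply $\operatorname{Av}_a$, and let $n\to\infty$. The error term disappears because $a\ge\lfloor\sqrt n\rfloor$. Insert (5.7) and (5.9). Then let $m\to\infty$ along a sequence with $m^{-1}\log K(m)\to\kappa$; the numbers $\beta$ and $\delta_l$ do not depend on $m$. Since $N=\sum_{l\le k}l$, we obtain
$$\eta\le\beta\kappa+(1-\delta_1)-\sum_{l=1}^kl(1-\delta_l)=\beta\kappa-\sum_{l=2}^kl(1-\delta_l).$$
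We have $1-\delta_l\ge\beta$ for $l\ge2$, and $0\le\beta\le1$. Therefore
$$\eta\le\beta\big(\kappa-(N-1)\big)\le\max\{0,\kappa-N+1\}.$$
This contradicts the choice of $\eta$, and Theorem 3 is proved. ∎
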